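\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remarks}[thm]{Remarks}
\newtheorem{para}[thm]{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}

\title[Finite cyclicity of spatial polycycles]{Finite cyclicity of spatial polycycles,\\
the Arnold--Ilyashenko--Yakovenko conjecture\\ for almost every family}
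\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a finite-parameter family of smooth vector fields in any dimension and a polycycle of one of these fields. A conjecture of Arnold, Ilyashenko and Yakovenko concerns typical families and vertices with real eigenvalues, at most one of them zero. It says that only finitely many limit cycles making a given number of turns are born from the polycycle. We prove this for almost every family when the eigenvalues are simple, an assumption which cannot be dropped. All resonances are allowed, and saddle-nodes may have any multiplicity. We also allow hyperbolic vertices with arbitrary spectrum. The number of cycles then grows at most polynomially with their period, and our exponent is optimal.
\end{abstract}

\maketitle

\section{Introduction}

\begin{para}{\sc Polycycle setup.}\label{setup}
Let $M$ be a Riemannian manifold of dimension $N\ge2$ and let $(X_\ep)_{\ep\in\R^k}$ be a $C^\infty$ family of vector fields on $M$. A \emph{connection} is a non-constant orbit which tends to an equilibrium in both directions of time. A \emph{circuit} of length $L$ is a cyclic sequence $\Ga=(o_1,\ga_1,\dots,o_L,\ga_L)$ in which $\ga_j$ is a connection from the equilibrium $o_j$ to $o_{j+1}$. The $o_j$ are the \emph{vertices}. Vertices and connections may be repeated. When the connections are distinct, $\Ga$ is a \emph{polycycle}.

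A \emph{limit cycle} is a periodic orbit which is an isolated fixed point of its Poincar\'e map. Circuits and periodic orbits (run once) are oriented closed curves. We compare them by the uniform distance up to reparametrization. A circuit $\Ga$ of $X_{\ep_0}$ has \emph{finite cyclicity} in the family if there is $C$ such that, for $|\ep-\ep_0|<1/C$, at most $C$ limit cycles of $X_\ep$ lie within distance $1/C$ of $\Ga$.

When $N>2$, a cycle may turn several times around a polycycle. The \emph{$m$-cyclicity} of a polycycle \cite[\S1.2.1]{Ka2} counts, for $\ep$ near $\ep_0$, the limit cycles which lie in a thin tube around it and meet a transversal to each connection exactly $m$ times. As the tube shrinks and $\ep$ tends to $\ep_0$, such a cycle approaches one of the finitely many circuits which use each connection $m$ times. So the $m$-cyclicity is finite as soon as these circuits have finite cyclicity.
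\end{para}

\begin{para}{\sc The conjecture.}
The Hilbert--Arnold problem asks for finite cyclicity in typical families on the two-sphere. Yu.~Ilyashenko and S.~Yakovenko \cite{IY2} solved it for polycycles with elementary vertices, and V.~Kaloshin \cite{Ka3} found an explicit bound. A solution of the whole planar problem has recently been announced \cite{HA}.

After \cite{IY2}, V.~Arnold asked what happens in space. Complex eigenvalues must be excluded, since L.~Shilnikov's saddle-focus loop \cite{Sh} has codimension one and infinite $m$-cyclicity. The following conjecture of Arnold, Ilyashenko and Yakovenko is recorded, for $\R^3$, in \cite[\S1.2.2]{Ka2}.

\begin{itemize}
\item[]\emph{Suppose that a polycycle has finite codimension and that, at each vertex, the eigenvalues are real and at most one of them is zero. Then its $m$-cyclicity is finite for every $m$.}
\end{itemize}

\noindent Here, finite codimension means that the polycycle occurs in a typical finite-parameter family.

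The most general result known to us is Kaloshin's \cite{Ka1,Ka2}. He obtains the bound $2^{(6Nkm)^2}$ when each vertex is of one of three kinds:
\begin{itemize}
\item a non-resonant saddle;
\item a saddle whose resonances all follow from the vanishing of a single combination of the eigenvalues with non-negative integer coefficients;
\item a saddle-node of multiplicity two whose non-zero eigenvalues are non-resonant.
\end{itemize}
Non-degenerate homoclinic loops in $\R^3$ are treated in \cite{GR}. Already in $\R^3$, Kaloshin's list leaves out the spectra $(-2,-1,1)$, $(0,-1,-2)$ and $(0,1,-1)$, as well as all saddle-nodes of higher multiplicity.
\end{para}

\begin{para}{\sc Almost every family.}
We understand the word ``typical'' in the sense of measure, as in the theory of prevalence \cite{HSY}. Fix a sequence $(V_i)$ of compactly supported vector fields on $M$ with the following two properties. First, for each ball of a countable basis of $M$, the $V_i$ supported in this ball span a dense subspace of the fields compactly supported in it. Second, $\sum_i\|V_i\|_{C^i}<\infty$. For $\la$ in the cube $[-1,1]^{\mathbb N}$, which carries the product of the uniform probability measures, set
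\[
X^\la_\ep=X_\ep+\sum_i\la_iV_i .
\]

\begin{thm}\label{thmA}
Let $(X_\ep)$ be any family. For almost every $\la$, the following holds for all $\ep_0$ at once. Every circuit of $X^\la_{\ep_0}$ whose vertices have real and simple eigenvalues has finite cyclicity in the family $(X^\la_\ep)_\ep$. In particular, every polycycle with such vertices has finite $m$-cyclicity for every $m$.
\end{thm}
\end{para}

\begin{para}{\sc Multiple and complex eigenvalues.}
The word ``simple'' has to be added to the conjecture. Indeed, following L.~Belyakov \cite{Be}, consider in $\R^3$ a homoclinic loop with eigenvalues $(-a,-a,1)$, where $0<a<1$. It occurs persistently in two-parameter families, and it is there a limit of Shilnikov loops. So its $1$-cyclicity is infinite. Our second theorem measures this failure.

Call a circuit \emph{admissible} if each vertex either is hyperbolic or has real and simple eigenvalues. The hyperbolic vertices persist for $\ep$ near $\ep_0$. Let $\om(\ep)\ge0$ be the largest imaginary part of their eigenvalues, and $\om=0$ if there is no such vertex. We say that an admissible circuit $\Ga$ of $X_{\ep_0}$, of length $L$, is \emph{tame} if there is $C$ such that, for $|\ep-\ep_0|<1/C$ and for all $T>0$, the field $X_\ep$ has at most
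\begin{equation}\label{tame}
C\,\bigl(1+\om(\ep)\,T\bigr)^L
\end{equation}
limit cycles of period at most $T$ within distance $1/C$ of $\Ga$.

\begin{thm}\label{thmB}
Let $(X_\ep)$ be any family. For almost every $\la$, all admissible circuits of all the fields $X^\la_\ep$ are tame in the family $(X^\la_\ep)_\ep$.
\end{thm}

Simple real eigenvalues remain real under perturbation, so Theorem \ref{thmB} implies Theorem \ref{thmA}. The exponent in \eqref{tame} is optimal: Shilnikov's coding \cite{Sh} gives at least $\mathrm{const}\cdot T^L$ cycles near his loop run $L$ times.
\end{para}

\begin{para}{\sc The method.}
The proofs in \cite{IY2,Ka2} integrate a normal form at each vertex by Pfaffian functions, and then eliminate these functions by A.~Khovanskii's method \cite{Kh}. In our generality no integrable normal form is available. The passage near a vertex can only be approximated by Pfaffian functions, and their number grows with the accuracy. Since the elimination differentiates the equations once for each function, the error cannot simply be neglected.

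We therefore fix the accuracy beforehand, by an argument which involves only the true flow. For almost every family, no perturbation which is exponentially small in the passage time can produce many solutions in arithmetic progression (Proposition \ref{noprog}). Next, we replace the longest passage by its Pfaffian approximation plus an arbitrary error of that size. The resulting set of approximate solutions has a bounded number of connected components, by induction on the number of passages. Each component is very small, for otherwise it would contain a progression.

Several tools are borrowed. The use of interpolation for colliding points goes back to \cite{GY}; we use Kergin's version, as is done in \cite{AL}. Its combination with a Borel--Cantelli argument is inspired by \cite{KH}, and the approximation by semialgebraic sets comes from Y.~Yomdin \cite{Yo}. The first case $n=0$ of our induction is close to a theorem of A.~Grigoriev \cite{Gr}.
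\end{para}

\begin{remarks}${}$

\noindent 1) The families given by Theorem \ref{thmB} are $C^\infty$-dense. We do not prove that they form a residual set, which is the sense of genericity in \cite{IY2,Ka2}. The condition in Proposition \ref{noprog} is of Diophantine type.

\noindent 2) The conjecture only asks for finiteness. Unlike Kaloshin, we give no explicit bound.
\end{remarks}

\section{Resonant charts and the passage map}\label{sec2}

Until Subsection \ref{final}, we fix a family, a parameter $\ep_0$ and an admissible circuit $\Ga$ of $X=X_{\ep_0}$. A non-hyperbolic vertex is called a \emph{saddle-node}. We also fix a large integer $\nu$, which bounds the order of the derivatives in use. Only finitely many $\la_i$ are allowed to be non-zero. The pair $\mu=(\ep,\la)$ stays in a small ball about $\mu_0=(\ep_0,0)$ and is often omitted from the notation.

Constants denoted by $C$ may depend on $\nu$ and on the number of parameters $\la_i$. The \emph{exponents} that we introduce depend on neither. This allows $\nu$ to be chosen last.

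\subsection{\sc Resonant charts.}
Let $o$ be a vertex. Let $S$ be the linear field which multiplies each real generalized eigenspace of $DX(o)$ by the real part of the eigenvalue. We use linear coordinates $(w,u)=(w,u^-,u^+)$ on $T_oM$, where $u^-$ is stable, $u^+$ is unstable, and $w\in\R$ is the coordinate on $\ker S$. At a hyperbolic vertex $w$ is absent, and all statements about it are void.

Choose $\alpha>0$ such that the non-zero eigenvalues of $S$ have modulus at least $2\alpha$. The operator $DX(o)-S$ commutes with $S$ and has imaginary spectrum. So there is a Euclidean structure for which the eigenspaces of $S$ are orthogonal and the symmetric part of $DX(o)-S$ has norm at most $\alpha/20$.

We use the following weak form of the finitely smooth resonant normal form theorem; see \cite{Ta,IY1,BK,Bo}.\footnote{The parameters are treated as center variables. One straightens a center manifold and removes, up to a high order along it, the terms which do not commute with $S$. The remainder is then removed by a finitely smooth conjugacy. No assumption is made on resonances or on the center dynamics.}

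\begin{thm}\label{NF}
Let $(X_\mu)$ be a $C^\infty$ finite-parameter family with $X_{\mu_0}=X$. For every finite $r$ there are charts $H_\mu$ near $o$, with $H_{\mu_0}(o)=0$ and $DH_{\mu_0}(o)=\mathrm{Id}$, in which $X_\mu$ reads
\[
Y_\mu=S+G_\mu,\qquad [S,G_\mu]=0 .
\]
Both $H_\mu$ and $G_\mu$ are of class $C^r$ jointly in the point and in $\mu$.
\end{thm}

As a \emph{first group} of parameters, take finitely many $\la_i$ such that the $2\nu$-jets of the $V_i$ at the vertices span all collections of such jets. Apply Theorem \ref{NF} with $r=3\nu$. Let $B(c)$ be the box $\{|w|,|u^-|,|u^+|\le c\}$. We take $c$ so small that the boxes $B(2c)$ of distinct vertices are disjoint, that none of them contains a connection of $\Ga$, and that
\begin{equation}\label{slow}
|\langle DG_\mu v,v\rangle|\le \tfrac{\alpha}{10}|v|^2,\qquad \|DY_\mu\|\le\|DX(o)\|+1\qquad\text{on }B(2c).
\end{equation}

The field $G$ is invariant under $e^{sS}$. Letting $s\to\pm\infty$, one sees that $G$ is tangent to $\{u^-=0\}$ and to $\{u^+=0\}$, and that on both subspaces its $w$-component is a function $p(w)$. By \eqref{slow}, along the orbits of $Y$ the norm $|u^-|$ decays and $|u^+|$ grows, at a rate at least $1.9\,\alpha$. The \emph{center orbit} of $w$ is the solution $\bar w(s)$ of $\dot w=p(w)$ which starts at $w$.

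On each connection $\ga$ of $\Ga$ we choose an \emph{exit point} $b_\ga$ and an \emph{entry point} $a_\ga$. The backward orbit of $b_\ga$ and the forward orbit of $a_\ga$ are required to lie in the interior of the respective boxes $B(c/2)$. Two functions are attached to these data.
\begin{itemize}
\item Near each $b_\ga$, let $f_\mu$ be the flow of $X^\la_\ep$, read in the charts, during the time that $X$ takes from $b_\ga$ to $a_\ga$.
\item At a saddle-node, let $g_\mu(w)$ be the list of the Taylor coefficients in $u$ of $Y_\mu$ at $(w,0)$. We keep the monomial fields which commute with $S$ and have degree at most $\nu$. One of these coefficients is $p$.
\end{itemize}
The function $g$ is used near the finite set $W$ made of $0$ and of the $w$-coordinates of the entry and exit points of the box. The center orbits of these coordinates tend to $0$ in one direction of time. Hence $p_{\mu_0}$ does not vanish on $W\smallsetminus\{0\}$.

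\subsection{\sc Crossing a box.}
Denote by $\vp^s$ the flow of $Y$ and by $\vp^s_G$ that of $G$. For $a=(w,u)$, let $\Phi_J(T,a)$ be the Taylor polynomial of degree $J$ of $u\mapsto\vp^T(w,u)$ at $u=0$. Consider the condition
\begin{equation}\label{star}
|e^{TS/2}u|<e^{-\alpha T/2},\qquad |\bar w(s)|<2c/3\quad\text{for }0\le s\le T .
\end{equation}

\begin{lemma}\label{box}
Let $a\in B(c/2)$ and let $T$ be large.
\begin{enumerate}
\item Suppose that the orbit of $a$ stays in $B(c)$ during the time $T$ and ends in $B(c/2)$. Then it stays in $B(2c/3)$ and \eqref{star} holds. Its end point is
\[
D(T,a):=e^{TS/2}\,\vp_G^T\bigl(e^{TS/2}a\bigr),
\]
and the $w$-coordinate of this point is within $e^{-\alpha T/2}$ of $\bar w(T)$.
\item Conversely, \eqref{star} implies that $D(T,a)$ is defined. If moreover $D(T,a)\in B(c/2)$, we are in the situation of {\rm(1)}.
\item Given $r$ and $Q$, there is $J$ such that, under \eqref{star} and for $T$ large enough, the derivatives of order at most $r$ of $D-\Phi_J$ at $(T,a)$ are bounded by $e^{-QT}$.
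\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{slow}, two orbits of $G$ move apart at a rate at most $\alpha/10$, in both directions of time.

(1) At time $T/2$ we have $|u|\le2ce^{-0.95\alpha T}$. The curve $s\mapsto e^{(T/2-s)S}\vp^s(a)$ is the $G$-orbit through that point as long as it lies in the box. It has the same $w$-coordinate as $\vp^s(a)$, and it satisfies $|u|\le 2ce^{-0.9\alpha T}$. So it lies in the box for $0\le s\le T$. This gives the formula for the end point and the first half of \eqref{star}. The center orbit stays within $2ce^{-0.8\alpha T}$ of this curve. Since it is monotone, the other claims follow.

(2) For $0\le\theta\le1$, the $G$-orbit of $(w,\theta e^{TS/2}u)$ stays within $e^{-0.4\alpha T}$ of the center orbit. The curve $s\mapsto e^{(s-T/2)S}\vp_G^s(e^{TS/2}a)$ goes from $a$ to $D(T,a)$, and it is a $Y$-orbit as long as it lies in the box. For $s\le T/2$, its coordinate $u^+$ is small, $w$ is close to $\bar w(s)$, and $|u^-|$ decreases. So it cannot leave $B(c)$. The same argument applies backward from $s=T$.

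(3) By \eqref{slow} and Gronwall's lemma, the derivatives of order $j$ of $\vp^T_G$, in $T$ and in the point, are at most $Ce^{j\alpha T/10}$ along the orbits considered in (2). Take the Taylor remainder of degree $J$ of $\vp_G^T$ in the variable $u$. At the point $e^{TS/2}a$, its derivatives of order at most $r$ are bounded by
\[
C\,e^{(J+1+r)\alpha T/10}\,e^{-(J+1-r)\alpha T/2}.
\]
Composing this remainder on both sides with $e^{TS/2}$ gives $D-\Phi_J$, and costs a factor $Ce^{(r+1)\|S\|T}$. It remains to take $J$ large.
\end{proof}

\subsection{\sc Moving the jets of $f$ and $g$.}\label{moving}
We now complete the list of parameters.

First we add auxiliary parameters to the first group. At each saddle-node, we compose $H_\mu$ with the time-one map of a small polynomial field $\chi$ of high degree which commutes with $S$. The coefficients of $\chi$ are appended to $\la$. They change the chart but not the vector field on $M$, and $Y_\mu$ still commutes with $S$.

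With these parameters, \emph{the first group moves the $\nu$-jets of $g$ on $W$ submersively at $\mu_0$}. Indeed, let $\pi$ be the projection of the jets of fields at a point $(w,0)$ onto those commuting with $S$, along the other eigenspaces of $\mathrm{ad}\,S$. It commutes with $\mathrm{ad}\,Y$. A variation $(V,\chi)$ changes $Y$ by $H_*V+[\zeta+\chi,Y]$, up to the sign of $\chi$, where $\zeta$ comes from the variation of the chart and depends only on $V$. This change commutes with $S$. So its jets on $W$ are those of
\[
\pi H_*V+[\pi\zeta+\chi,Y].
\]
On $W$, the field $\pi\zeta+\chi$ may have any jets commuting with $S$. At $w=0$ we give it the zero jet and obtain any desired variation from $V$. At the other points of $W$ the field $Y$ does not vanish, so $\mathrm{ad}\,Y$ is onto at the level of jets. This proves the claim.

Next, choose on each connection a small ball which is disjoint from the boxes and from the other connections. The \emph{second group} of parameters corresponds to finitely many $V_i$ supported in these balls. It changes neither the charts nor $Y_\mu$. In flow-box coordinates, the variation of $f$ is the integral of $V$ along the orbits. So the $V_i$ can be chosen so that \emph{the second group moves the $\nu$-jets of $f$ at the exit points submersively}.

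We recall Kergin interpolation \cite{Ke,MM}. To $n$ nodes in a ball and a function $\psi\in C^{n-1}$ it associates a polynomial of degree less than $n$. This polynomial is linear in $\psi$, is bounded by $C\|\psi\|_{C^{n-1}}$, and depends continuously on the nodes. It has the same $r$-jet as $\psi$ at each node repeated $r+1$ times. When all nodes coincide, it is the Taylor polynomial.

We restrict $f$ to small open \emph{exit balls} about the $b_\ga$, and $g$ to small open intervals about the points of $W$. Their closures lie in the interior of $B(c/2)$. By continuity, each group of parameters still moves the Kergin polynomials submersively, uniformly in the nodes. Hence:
\begin{itemize}
\item[(K)] \emph{Take at most $n$ points in the domain of $f$, with $n(r+1)\le\nu$, and a function $\psi$ on this domain. There is a variation $\dot\la$ of the second group, with $|\dot\la|\le C\|\psi\|_{C^{n(r+1)}}$, such that $\partial_\la f\cdot\dot\la$ and $\psi$ have the same $r$-jets at these points. The same holds for $g$ and the first group.}
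\end{itemize}

\subsection{\sc The passage map.}
Let $\eta$ and $t_*$ be small positive numbers, with $t_*<1/60$. For $i=1,2,3$, let $U^i$ be the union of the open balls of radius $i\eta$ about the entry points. Let $\Sigma^i\subset U^i$ be the union of the concentric discs orthogonal to $X$. We take $\eta$ so small that $f^{-1}(U^3)$ is relatively compact in the exit balls. We also require the $w$-coordinates on $U^3$ and on $f^{-1}(U^3)$ to stay in a compact part of the domain of $g$.

\begin{defn}
Let $\Om^i_\mu$ be the set of pairs $z=(t,a)$, with $0<t<it_*$ and $a\in\Sigma^i$, which have the following properties. The orbit of $a$ stays in $B(c)$ during the time $T=-\log t$, its end point $D(z)$ lies in an exit ball, and the point
\[
F_\mu(z):=f_\mu(D(z))
\]
lies in $U^i$. The map $F_\mu$ is the \emph{passage map}.
\end{defn}

These sets are open, by Lemma \ref{box}. We realize disjoint unions by far apart isometric copies, so that $\Om^i_\mu$ and $U^i$ are bounded subsets of $\R^N$.

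\begin{lemma}\label{bounds}
There is an integer $\La\ge2$, depending only on the linear parts at the vertices, such that the following holds for $\eta$ and $t_*$ small. The map $F_\mu$ is injective on $\Om^3_\mu$, and for every $z=(t,a)\in\Om^2_\mu$:
\begin{enumerate}
\item the ball of radius $t^\La$ about $(z,\mu)$ consists of pairs $(z',\mu')$ with $z'\in\Om^3_{\mu'}$, and there the derivatives of $F$ of order $j\in[1,\nu]$ are at most $t^{-j\La}$;
\item $F_\mu^{-1}$ is defined on the ball of radius $t^\La$ about $F_\mu(z)$ and satisfies the same bounds.
\end{enumerate}
In particular,
\begin{equation}\label{inj}
|F(z)-F(z')|\ge t^\La\min(1,|z-z'|)\qquad\text{for all }z'\in\Om^3_\mu .
\end{equation}
\end{lemma}

\begin{proof}
If $F$ were not injective, an orbit segment of positive duration contained in a box would join two points of $\Sigma^3$. Suppose that this happens as $\eta\to0$ and $\mu\to\mu_0$. The durations are bounded below, by transversality. If they are bounded above, some $a_{\ga'}$ is reached from some $a_\ga$ in positive time, which is impossible. Otherwise the whole backward orbit of some $a_{\ga'}$ lies in the box, which was excluded.

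Let $\La_0$ exceed $\|DX(o)\|+1$ at all vertices. By Gronwall's lemma, the derivatives of order $j$ of the flow in $(T,a,\mu)$ are at most $Ce^{j\La_0T}$. Since $\Sigma^3$ is transverse to the field, we also have $\|(D_zF)^{-1}\|\le Ce^{\La_0T}$. Now (1) follows from Lemma \ref{box}(1). Item (2) follows from the inverse function theorem, after multiplying the exponent by a fixed number. The constants $C$ are absorbed by decreasing $t_*$.
\end{proof}

We write $\bF=(F,f,g)$. A point at which $F$ is evaluated is a \emph{passage point}. A point at which $f$ or $g$ is evaluated is an \emph{ordinary point}, more precisely an $f$-point or a $g$-point. Let $\sigma\ge2\La$ be an integer. A finite set of points is \emph{$\sigma$-separated} if
\[
|F(z)-f(y)|>t^\sigma
\]
for each of its passage points $z=(t,a)$ and each of its $f$-points $y$.

\begin{lemma}\label{control}
Given $n,r,\sigma$, there is an exponent $E$ with the following property. Take a $\sigma$-separated set of at most $n$ points whose passage points lie in $\Om^2_\mu$ and satisfy $t\ge t_0$, where $0<t_0\le t_*$. Take a triple of functions $e=(e_F,e_f,e_g)$. Then there is $\dot\la$, with $|\dot\la|\le Ct_0^{-E}\|e\|_{C^{n(r+1)}}$, such that $\partial_\la\bF\cdot\dot\la$ and $e$ have the same $r$-jets at these points.
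\end{lemma}

\begin{proof}
First match $e_g$ by (K), using the first group. Subtract the effect of this variation from $e_F$ and $e_f$; it is controlled by Lemma \ref{bounds}(1). The second group does not change $g$, and it changes $f$ and $F$ by $\dot f$ and $\dot f\circ D$ respectively.

For each passage point $z_i=(t_i,a_i)$, take a standard cut-off function $\theta_i$, equal to $1$ near $F(z_i)$ and supported within $t_i^\sigma/2$ of this point. Set $\theta=1-\prod_i(1-\theta_i\circ f)$ and
\[
\psi=(1-\theta)\,e_f+\theta\cdot\bigl(e_F\circ F^{-1}\circ f\bigr).
\]
By separation, $\psi=e_f$ near the $f$-points. Also $\psi\circ D=e_F$ near the passage points. By Lemma \ref{bounds}, the norm of $\psi$ is at most $Ct_0^{-E}\|e\|$. It remains to apply (K) to $\psi$.
\end{proof}

\section{Systems and progressions}

\subsection{\sc Systems.}
At a hyperbolic vertex $o$, let $\om_o(\mu)$ be the largest imaginary part of the eigenvalues of $DY_\mu(0)$. At a saddle-node set $\om_o=0$. A \emph{window} at $o$ is an open interval of times $T$ of length at most $1/\om_o(\mu)$. If $\om_o(\mu)=0$, it may be unbounded.

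\begin{defn}
A \emph{configuration} $x$ consists of $n$ passage points in $\Om^1_\mu$, of $n'$ ordinary points, and of some free real variables. Each point lies in a prescribed disc, ball or interval. The time of each passage point lies in a prescribed window. The set of points is $\sigma$-separated.

A \emph{system} of order $r$ is a finite list of polynomial equations and inequalities, strict or not, in $x$ and in the $r$-jets of $\bF$ at the points of $x$. Only the components of $g$ of degree at most $r$ may occur. The \emph{format} of the system consists of $n,n',r,\sigma$ and of bounds for the number of free variables, the number of conditions and their degrees. A system is \emph{square} if it consists of $\dim x$ equations. A solution of a square system is \emph{non-degenerate} if the Jacobian determinant does not vanish there.
\end{defn}

Configurations form an open subset of a Euclidean space. The following statement, proved in Section \ref{sec4}, is the core of the paper.

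\begin{thm}\label{finite}
Fix a format and let $\nu$ be large enough. For almost every $\la$, the number of connected components of the solution set of a system of this format is bounded, independently of $\ep$, of the coefficients and of the windows.
\end{thm}

From now on, ``bounded'' has this meaning: the bound may depend on $\la$ and on the format.

We also need systems involving a \emph{chain} of functions $\phi_1(s_1),\dots,\phi_l(s_l)$. Each $s_j$ is a free variable or a $g$-point, restricted to an open interval on which $\phi_j$ solves an equation
\[
P_j\,\phi_j'=Q_j .
\]
Here $P_j$ is a polynomial in $s_j$ and, for a $g$-point, in the jet of $g$ at $s_j$. It does not vanish on the interval. The polynomial $Q_j$ may also involve those of $\phi_1,\dots,\phi_j$ which have the same argument. The conditions of the system may involve the values of the $\phi_j$. The format now includes $l$ and the degrees of $P_j$ and $Q_j$. It includes neither the intervals nor the initial conditions.

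The next lemma is Khovanskii's method \cite{Kh}. Its proof is recalled in Appendix \ref{app}.

\begin{lemma}\label{khov}${}$
\begin{enumerate}
\item If the solution set of a system has at least $B$ components, then some square system with the same points and the same chain has at least $B$ non-degenerate solutions.
\item If a square system with a chain of length $l\ge1$ has at least $B$ non-degenerate solutions, then the solution set of some system with the same points and a chain of length $l-1$ has at least $B$ components.
\end{enumerate}
In both cases the new format depends only on the old one.
\end{lemma}

So, for given $(n,n')$, it suffices to bound the number of non-degenerate solutions of square systems without chain. Theorem \ref{finite} then holds for systems with chains as well.

\subsection{\sc A Pfaffian model for the passage.}

\begin{lemma}\label{model}
Assume Theorem \ref{finite} for $n=0$. Fix $J$, $r$, a disc of $\Sigma^1$ and a window. Consider the set of triples $(z,b,\bj)$ with the following properties:
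\begin{itemize}
\item $z=(t,a)$, where $a$ lies in the disc and $T=-\log t$ lies in the window;
\item \eqref{star} holds, and $\bar w(T)$ lies in the domain of $g$;
\item $b=\Phi_J(T,a)$ lies in an exit ball, and $\bj$ is the $r$-jet of $f\circ\Phi_J$ at $z$.
\end{itemize}
For almost every $\la$, this set is a union of a bounded number of projections of solution sets of systems with chains. These systems have no passage point, their only $f$-point is $b$, and their format does not depend on $\nu$ or $\mu$.
\end{lemma}

\begin{proof}
Take $T$ as a free variable. Its real exponentials form a chain, which expresses $t=e^{-T}$ and the first half of \eqref{star}.

Let $Z(T)$ be the matrix of the pull-back by $\zeta\mapsto\vp^T((w,0)+\zeta)-(\bar w(T),0)$, acting on polynomials in $\zeta$ truncated above the degree $J+r$. It solves
\[
\dot Z=Z\,A(\bar w(T)),\qquad Z(0)=\mathrm{Id},
\]
where $A(w)$ is the derivation along $Y((w,0)+\zeta)-Y(w,0)$. Since $\partial_T\vp^T=Y\circ\vp^T$, both $b$ and $\bj$ are polynomials in $1/t$, $a$, $\bar w(T)$, $Z(T)$, a jet of $Y$ at $(\bar w(T),0)$ and a jet of $f$ at $b$. So it remains to express $\bar w(T)$ and $Z(T)$.

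At a hyperbolic vertex, $Z(T)=e^{TA}$. The imaginary parts $\beta$ of the eigenvalues of $A$ are at most $(J+r)\om_o$ in modulus. Cover the window by a bounded number of intervals on which $|\beta(T-T_0)|<1$ for all these $\beta$ and some $T_0$. On each of them, the entries of $e^{TA}$ are polynomials in $T$, in real exponentials, and in the cosines and sines of $\beta(T-T_0)$. The latter are rational in $\tan(\beta(T-T_0)/2)$, which solves a Riccati equation.

Consider now a saddle-node. By (K), the set of $(w,\ep,\la)$ where the $(k+1)$-jet of $p$ vanishes has codimension $k+2$. So for almost every $\la$ the zeroes of $p$ in the domain of $g$ are isolated, for all $\ep$. Their number is bounded, by the case $n=0$. The matrix $DY(w,0)$ commutes with $S$, which has simple spectrum, so it is diagonal. Hence $A(w)$ is triangular in the monomial basis ordered by degree.

If $w$ is one of the zeroes of $p$, then $\bar w(T)=w$ and $Z(T)=e^{TA(w)}$, with real eigenvalues. We conclude as above.

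Otherwise $w$ and $\bar w=\bar w(T)$ lie in the same component $I$ of $\{|w|<c,\ p\ne0\}$. A bounded number of such components meet the domain of $g$. On $I$, choose a function $\tau$ and an invertible triangular matrix $\Psi$ such that
\[
p\,\tau'=1,\qquad p\,\Psi'=\Psi A .
\]
Since $A$ is triangular, $\tau$ and the entries of $\Psi$, suitably ordered, form a chain. Take $w$ and $\bar w$ as $g$-points in $I$. The required relations are $T=\tau(\bar w)-\tau(w)$ and $\Psi(w)Z=\Psi(\bar w)$. The second half of \eqref{star} is automatic, because the center orbit is monotone.
\end{proof}

\subsection{\sc Progressions.}\label{progr}
Fix the format of a square system without chain, and distinguish one of its points, denoted by $z$. It may be a passage point or an ordinary one. Let $\ell$ be the number of coefficients of such a system, and set
\[
K=k+\ell+N+3,\qquad R=K(n+n')(r+2).
\]
The equations still make sense when $\bF$ is replaced by $\bF+e$, with $e$ of class $C^R$. To first order, a non-degenerate solution moves linearly with the $r$-jets of the functions at its points. Given a center $z_0\ne z$, set $\xi=|z-z_0|$. We say that a non-degenerate solution is \emph{mobile} if $z$ differs from its other points and if some variation of the $r$-jet at $z$ alone changes $\xi$ to first order. Here and below, only points of the same function are compared.

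\begin{defn}
A \emph{progression} for $\bF+e$, with integer pattern $j_1<\dots<j_K$ and depth $t_0$, consists of a center $z_0$ and of mobile solutions $x^1,\dots,x^K$ of the same equations, such that:
\begin{enumerate}
\item $\xi(x^i)=\xi_0+j_i\Delta$ for some numbers $\xi_0$ and $\Delta$;
\item the distinguished point of $x^i$ is not a point of $x^{i'}$ for $i'\ne i$;
\item the passage points lie in $\Om^2_\mu$ and satisfy $t\ge t_0$, and the points of all the $x^i$ together form a $2\sigma$-separated set.
\end{enumerate}
Condition (3) refers to the unperturbed $\bF$, and it replaces the constraints on configurations.
\end{defn}

\begin{prop}\label{noprog}
There is an integer $q\ge\sigma$, depending only on the format, with the following property. For each pattern and almost every $\la$, there is $\kappa>0$ such that $\bF_{\ep,\la}+e$ has no progression of depth $t_0$ whenever $0<t_0\le t_*$ and $\|e\|_{C^R}\le\kappa t_0^q$. This holds for all $\ep$ and all coefficients.
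\end{prop}

\begin{proof}
Let $d=K(n+n')N$, which bounds the number of coordinates of the points of a progression, and let $A=k+d+3$. Fix $t_0$ and a mesh $h=\kappa_0t_0^{q_0}$, where $q_0\ge2\La$ is large and $\kappa_0$ is small. We claim that
\begin{equation}\label{claim}
\mathrm{meas}\,\bigl\{\la:\ \text{some }\bF_{\ep,\la}+e\text{ with }\|e\|_{C^R}\le h^A\text{ has a progression of depth }t_0\bigr\}\le Ch .
\end{equation}
The sum of these bounds over $t_0=2^{-i}t_*$ is at most $C\kappa_0$. Letting $\kappa_0\to0$ then gives the proposition with $q=\max(\sigma,q_0A)$.

\smallskip
\noindent{\sc Approximation.} Consider the grid of mesh $h$ in the variables (point, $\ep$, $\la$). Glue the Taylor polynomials of $\bF$ of degree $\bar d=2(A+R+2)$ at the nodes by a partition of unity made of tensor B-splines of class $C^{R+2}$. At the nodes outside the domain, use the zero polynomial. We get a triple $\tilde\bF$ which is polynomial of bounded degree on each cube of the grid. Within distance $t_0^\La/2$ of the points allowed in a progression, Lemma \ref{bounds} gives
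\[
\|\tilde\bF-\bF\|_{C^{R+1}}\le C\,t_0^{-\La(\bar d+1)}h^{\bar d-R}\le h^A .
\]

\smallskip
\noindent{\sc Absorbing the errors.} Suppose that $\bF_{\ep,\la}+e$ has a progression, and fix $\ep$ and its points. Endow the space of $(r+1)$-jets at these points with the quotient of the $C^R$ norm. By Lemma \ref{control}, the derivative at $\la$ of the map $\la'\mapsto(\text{jets of }\bF_{\ep,\la'})$ has a right inverse of norm at most $Ct_0^{-E}$.

We increase $E$ so as to account for Lemma \ref{bounds}(1) and for cutting off at distance $t_0^\La/2$ from the points. Then the map $\la'\mapsto(\text{jets of }\tilde\bF_{\ep,\la'})$ has two properties. Its value at $\la$ is within $Ct_0^{-E}h^A$ of the jets of $\bF_{\ep,\la}+e$. On the ball $|\la'-\la|\le h^{A-1}$, its derivative is within $Ct_0^{-E}h^{A-1}$ of the derivative just considered.

Take $q_0\ge2E$. For $\kappa_0$ small, the contraction principle gives $\la'$ in this ball such that $\tilde\bF_{\ep,\la'}$ has exactly the jets of $\bF_{\ep,\la}+e$. Moreover, the jet map is a submersion at $\la'$. Thus the $x^i$ form a progression for $\tilde\bF_{\ep,\la'}$. Varying the jet at the distinguished point of $x^i$ alone changes $\xi(x^i)$ and none of the other $\xi(x^{i'})$. Therefore the $K$ functions $\xi(x^i)$ have independent differentials with respect to $\la'$.

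\smallskip
\noindent{\sc Counting dimensions.} Prescribe the cubes which contain $\la'$, $\ep$ and each of the points. The data are then polynomial. Consider the tuples
\[
(\la',\ \ep,\ \text{coefficients},\ z_0,\ x^1,\dots,x^K)
\]
in which the $x^i$ are non-degenerate solutions, the $\xi(x^i)$ are positive and follow the pattern, and their differentials in $\la'$ are independent. They form a semialgebraic set of bounded complexity. Its dimension is at most
\[
\dim\la+k+\ell+N-(K-2)=\dim\la-1 .
\]
So $\la'$ lies in an algebraic hypersurface of bounded degree. By \cite{Wo}, the $h^{A-1}$-neighborhood of the part of such a hypersurface inside a cube of side $h$ has volume at most $Ch^{\dim\la-1}h^{A-1}$. There are at most $Ch^{-\dim\la-k-d}$ choices of cubes. The total volume is at most $Ch^{A-2-k-d}=Ch$, which proves \eqref{claim}.
\end{proof}

\section{Finiteness. Proof of Theorems \ref{finite} and \ref{thmB}}\label{sec4}

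\subsection{\sc The induction.}
We prove Theorem \ref{finite} by induction on $(n,n')$ in the lexicographic order. For $n=n'=0$ it follows from Lemma \ref{khov} and B\'ezout's theorem. Each step appeals to finitely many earlier formats, which do not depend on $\nu$. So a finite $\nu$ suffices for the whole argument.

By Lemma \ref{khov}, we have to bound the size of a finite set of non-degenerate solutions of a square system. After a small change of the constant terms, we may assume that in each of these solutions the points are distinct.

If $n\ge1$, we split the set into $n$ parts according to the passage point with the smallest $t$. We treat one part, and distinguish this point $z=(t,a)$. If $n=0$, we distinguish an ordinary point $z$ and agree that $t=t_*$ in the formulas below. In both cases we write $t=t(z)$.

Let $\mathcal Z$ be the set of the distinguished points of our solutions. Replace $z$ and the jet at $z$ by constants. The solutions with this distinguished point become isolated solutions of a system with one point fewer, so their number is bounded. It remains to bound the size of $\mathcal Z$.

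Let $K,R,q$ be as in Subsection \ref{progr}. The argument below involves finitely many patterns; let $\kappa$ be given by Proposition \ref{noprog} for all of them. Let $\kappa_1>0$ be small. We use two kinds of \emph{gauges} $\rho$, each with its own region:
\begin{itemize}
\item[(a)] if $n\ge1$, the gauge $\rho(z)=t^{q+1}$, on the region $t<\kappa_1$;
\item[(b)] for $z^*\in\mathcal Z$, the gauge $\rho(z)=|z-z^*|$, on the region $0<|z-z^*|<\kappa_1t(z^*)^{q+1}$.
\end{itemize}
For $\kappa_1$ small, both satisfy $\rho(z)\le t(z)^{q+1}$.

\begin{prop}\label{cover}
For each gauge, the part of $\mathcal Z$ in its region is covered by a bounded number of balls $\{|z-z_0|<\rho(z_0)/4\}$, with $z_0$ in the region. The bound does not depend on $z^*$.
\end{prop}

The proof occupies the next two subsections.

\subsection{\sc The relaxed set.}
Let $d(x)$ be the distance from $z$ to the other points of $x$ belonging to the same function, with $d=\infty$ if there are none. Set
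\[
\delta(x)=\min(\rho(z),d(x)).
\]
We define an approximation $\bj^{\rm app}(x)$ of the true $(r+1)$-jet $j^{r+1}\bF(z)$.
\begin{itemize}
\item[(i)] If $d<\rho$, use the Taylor polynomial of degree $\bar d=2(R+r+3)$ at a nearest point of $x$.
\item[(ii)] If $d\ge\rho$ and the gauge is (b), use the Taylor polynomial of degree $\bar d$ at $z^*$.
\item[(iii)] If $d\ge\rho$ and the gauge is (a), use the jet of $f\circ\Phi_J$, under the conditions of Lemma \ref{model}. Here $J$ is given by Lemma \ref{box}(3) for the order $r+1$ and a large $Q$.
\end{itemize}
In all cases,
\begin{equation}\label{app-err}
|\bj^{\rm app}(x)-j^{r+1}\bF(z)|\le\delta^{R+1}.
\end{equation}
Indeed, in (i) and (ii) the derivatives of order $\bar d+1$ are at most $C\delta^{-(\bar d+1)/2}$, by Lemma \ref{bounds} and the inequality $q\ge2\La$. So the error is at most $C\delta^{(\bar d+1)/2-r-1}$. In (iii) we have $\delta=t^{q+1}$. Composing with $f$ and passing to the variable $t$ cost a fixed power of $1/t$, so a large $Q$ suffices. The constants are absorbed by taking $\kappa_1$ small.

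The \emph{relaxed set} $\cR$ consists of the pairs $(x,\bj)$, where $\bj$ is an $(r+1)$-jet at $z$, such that:
\begin{itemize}
\item when $\bj$ is substituted for the true jet at $z$, the point $x$ is a non-degenerate solution and satisfies the inequalities imposed on configurations (discs, balls, intervals, windows, $t<t_*$, value in $U^1$, separation);
\item $z$ lies in the region of the gauge, $d(x)>0$, and no passage point of $x$ has a smaller $t$;
\item $|\bj-\bj^{\rm app}(x)|\le\delta^{R+1}$.
\end{itemize}
Here $z$ and $\bj$ are free variables, while the other passage points lie in $\Om^1_\mu$. In case (iii) we also require the new $f$-point $b=\Phi_J(T,a)$ to be $3(q+1)$-separated from the other passage points.

\begin{lemma}\label{relaxed}
The set $\cR$ has a bounded number of components. It contains $(x,j^{r+1}\bF(z))$ for each of our solutions with $z$ in the region. At every point of $\cR$ we have
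\begin{equation}\label{near}
|\bj-j^{r+1}\bF(z)|\le2\delta^{R+1}.
\end{equation}
If $n\ge1$, we also have $z\in\Om^2_\mu$, and $|F(z)-f(y)|>t^\sigma/2$ for the $f$-points $y$ of $x$.
\end{lemma}

\begin{proof}
By construction and Lemma \ref{model}, $\cR$ is a union of a bounded number of projections of solution sets of systems with chains. These systems have one passage point fewer or, if $n=0$, one ordinary point fewer. In (ii) the Taylor coefficients at $z^*$ only enter their coefficients. The first claim follows from the induction hypothesis.

Consider one of our solutions. In case (iii), the conditions of Lemma \ref{model} hold by Lemma \ref{box}. Any other passage point $z_i=(t_i,a_i)$ satisfies
\[
|z_i-z|\ge\max(t^{q+1},t_i-t)\ge(t_i/2)^{q+1}.
\]
So, by \eqref{inj} and \eqref{app-err},
\[
|F(z_i)-f(b)|\ge t_i^\La(t_i/2)^{q+1}-t_i^{(q+1)(R+1)}>t_i^{3(q+1)} .
\]
The second claim now follows from \eqref{app-err}.

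Finally, take any point of $\cR$. When $n\ge1$, the true passage from $z$ exists, by Lemma \ref{bounds}(1) in cases (i) and (ii), and by Lemma \ref{box}(2),(3) in case (iii). Hence \eqref{app-err} applies and gives \eqref{near}. The value of $\bj$ lies in $U^1$ and is at distance more than $t^\sigma$ from each $f(y)$. The last claims follow.
\end{proof}

\subsection{\sc The components are small.}
Let $\mathcal C$ be a component of $\cR$. Let $z_0$ be the distinguished point of one of its elements, and set $\rho_0=\rho(z_0)$ and $\xi=|z-z_0|$. Proposition \ref{cover} follows from Lemma \ref{relaxed} if we show that $\xi<\rho_0/4$ on $\mathcal C$. Suppose the contrary. By connectedness, $\xi$ takes on $\mathcal C$ every value in $(0,\rho_0/4)$. We are going to build a progression.

\smallskip
\noindent{\sc Mobility.} Regard the equations as equations in $x$ and in a free $r$-jet at $z$. By non-degeneracy, near each point coming from $\cR$ they define a manifold. Its tangent vectors are the first-order displacements of the solution caused by variations of the jet at $z$. So mobility means that $\xi$ is regular on this manifold. By Sard's theorem, for $\nu$ large, the critical values of $\xi$ have measure zero.

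Let $K'$ be a large integer depending only on the format, and let $\Delta=\rho_0/(8K')$. Choose $\xi_0\in(0,\rho_0/8)$ such that $\xi_0+j\Delta$ is a regular value for $1\le j\le K'$. Pick $(x^j,\bj^j)\in\mathcal C$ with $\xi(x^j)=\xi_0+j\Delta$. The distinguished points $z^j$ are at mutual distance at least $\Delta$.

\smallskip
\noindent{\sc Removing collisions.} For $j\ne j'$, we say that the ordered pair $(j,j')$ has a \emph{collision} in either of the following cases:
\begin{itemize}
\item[(I)] some point of $x^{j'}$ is at distance less than $\Delta/2$ from $z^j$;
\item[(II)] some passage point $\hat z=(\hat t,\hat a)$ of $x^j$ and some $f$-point $y$ of $x^{j'}$ satisfy $|F(\hat z)-f(y)|\le\hat t^{\,2\sigma}$.
\end{itemize}
Color each pair $j<j'$ by the list of the collisions of $(j,j')$ and of $(j',j)$, with the labels of the points involved. If $K'$ is large, Ramsey's theorem gives $K$ indices all of whose pairs have the same color. We claim that this color is the empty list.

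Otherwise there are three indices, say $1,2,3$ in increasing or decreasing order, such that the same collision occurs for $(1,2)$, $(1,3)$ and $(2,3)$. In case (I) we get $|z^1-z^2|<\Delta$, which is false.

In case (II), let $A_j=F(\hat z^j)$ and $B_j=f(y^j)$ be the values involved, and let $t_j=t(\hat z^j)$. Both $A_1$ and $A_2$ are close to $B_3$, so $|A_1-A_2|\le t_1^{2\sigma}+t_2^{2\sigma}$. Applying \eqref{inj} at the point with the larger $t$, we get $t_1\le2t_2$. Since $t_2<1/20$, it follows that
\[
|A_2-B_2|\le|A_2-B_3|+|B_3-A_1|+|A_1-B_2|\le(1+2\cdot4^\sigma)\,t_2^{2\sigma}<t_2^\sigma/2 .
\]
This contradicts the separation within $x^2$, given by the definition of $\cR$ and by Lemma \ref{relaxed}. We keep only these $K$ indices.

\smallskip
\noindent{\sc The perturbation.} Let $\delta_j=\delta(x^j)$ and $r_j=\min(\Delta,\delta_j)/4$. Since $\delta_j\le\rho(z^j)\le2\rho_0$, we have $r_j\ge\delta_j/(64K')$. The balls of radius $r_j$ about the $z^j$ are disjoint and contain no other point of the $K$ configurations.

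Take the polynomial of degree $r+1$ whose jet at $z^j$ is $\bj^j-j^{r+1}\bF(z^j)$, and multiply it by a standard cut-off function supported in the $j$-th ball. Let $e$ be the sum of these functions, viewed as a perturbation of the function evaluated at $z$. By \eqref{near},
\[
\|e\|_{C^R}\le C\max_j\,\delta_j^{R+1}r_j^{-R}\le C\rho_0 .
\]
The $x^j$ form a progression for $\bF+e$, of depth $t_0=t(z_0)/2$. For both kinds of gauges, $\rho_0\le\kappa_1(4t_0)^q$. If $\kappa_1$ is small enough, then $\|e\|_{C^R}\le\kappa t_0^q$, which contradicts Proposition \ref{noprog}. This proves Proposition \ref{cover}.\qed

\subsection{\sc End of the proof of Theorem \ref{finite}.}
By Proposition \ref{cover} for the gauge (a), the set $\mathcal Z$ splits into a bounded number of parts $\mathcal Z_0$ such that
\[
\operatorname{diam}\mathcal Z_0<\kappa_1t(z^*)^{q+1}\qquad\text{for all }z^*\in\mathcal Z_0 .
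\]
For the points with $t\ge\kappa_1$, and when $n=0$, this only uses the fact that the domain is bounded.

Take such a part. There is a number $C_N$ such that every set of positive diameter in $\R^N$ splits into $C_N$ subsets of at most one eighth of its diameter. Suppose that $\mathcal Z_0$ has more than $C_N^{\,j}$ elements. Keeping each time the largest subset, we get $\mathcal Z_0\supset\dots\supset\mathcal Z_j$, each with at least two elements, and with diameters decreasing by a factor at least $8$.

Choose $z^*\in\mathcal Z_j$. Each $\mathcal Z_i$ contains a point whose distance to $z^*$ lies between $\frac12\operatorname{diam}\mathcal Z_i$ and $\operatorname{diam}\mathcal Z_i$. These $j+1$ distances decrease by a factor at least $4$. So no two of the points lie in the same ball of Proposition \ref{cover} for the gauge (b) centered at $z^*$. Hence $j$ is bounded, and so is the size of $\mathcal Z$.\qed

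\subsection{\sc Proof of Theorem \ref{thmB}.}\label{final}
We first prove a local statement. Circuits are now parametrized, so that they are points of the separable space $C^0(S^1,M)$.

\begin{prop}\label{local}
Let $\Ga$ be an admissible circuit of $X_{\ep_0}$, of length $L$. There are a finite set $I$ of indices and a neighborhood $\cU$ of $(\ep_0,\Ga)$ with the following property. For almost every small $\la\in\R^I$, every admissible circuit $\Ga'$ of $X^\la_{\ep'}$ of length $L$ with $(\ep',\Ga')\in\cU$ is tame.
\end{prop}

\begin{proof}
Use the construction of Section \ref{sec2}. For $\mu$ near $\mu_0$, a periodic orbit close enough to $\Ga$ crosses the discs of $\Sigma^1$ at points $a_1,\dots,a_L$. After each $a_j$, it spends a long time $T_j$ in a box and then follows the next connection. Thus it gives a solution of the system
\[
F(t_j,a_j)=a_{j+1},\qquad j\in\mathbb Z/L\mathbb Z,
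\]
in $L$ passage points of $\Om^1_\mu$. The times $T_j=-\log t_j$ are less than the period. Distinct limit cycles give distinct isolated solutions.

By Theorem \ref{finite}, for almost every $\la$ the number of these solutions is bounded once the $L$ windows are chosen. The auxiliary parameters of Subsection \ref{moving} do not affect the vector field, so Fubini's theorem removes them.

It remains to count the windows needed for the cycles of period at most $T$ near $\Ga'$. At a saddle-node of $\Ga$ one window suffices. Consider a passage through the box of a hyperbolic vertex $o$ of $\Ga$. If the corresponding arc of $\Ga'$ contains the equilibrium of this box, then $\om_o\le\om$, where $\om$ refers to $\Ga'$. In this case $2(1+\om T)$ windows suffice. If it does not, the time $T_j$ is bounded for the cycles near $\Ga'$, and so is the number of windows. This gives \eqref{tame}.
\end{proof}

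Fix $L$, and let $\cU$ run through a countable basis of open sets of $\R^k\times C^0(S^1,M)$. Let $\mathcal A_\cU$ be the set of $\la\in[-1,1]^{\mathbb N}$ for which there is $(\ep,\Ga)\in\cU$ such that $\Ga$ is a non-tame admissible circuit of $X^\la_\ep$ of length $L$. This set is defined from Borel conditions by countable operations and by existential quantifiers over Polish spaces. So it is a Souslin set, hence measurable.

For a finite set $I$ of indices, the \emph{$I$-slice} through $\la$ is obtained by freezing the coordinates outside $I$. By Fubini's theorem, almost every $\la\in\mathcal A_\cU$ has the following property:
\begin{itemize}
\item[($*$)] for every finite $I$, the set $\mathcal A_\cU$ has positive measure in every neighborhood of $\la$ in its $I$-slice.
\end{itemize}
Suppose that some $X^\la_{\ep_0}$ has a non-tame admissible circuit $\Ga$ of length $L$. Apply Proposition \ref{local} to the family $(X^\la_\ep)_\ep$. It gives a basic open set $\cU$ such that $\la$ lies in $\mathcal A_\cU$ and ($*$) fails. So $\la$ belongs to one of countably many null sets. This proves Theorem \ref{thmB}, and with it Theorem \ref{thmA}.\qed

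\appendix
\section{Proof of Lemma \ref{khov}}\label{app}

\noindent{\sc First part.} With a new free variable $v$, an inequality $P>0$ becomes $v^2P=1$, and $P\ge0$ becomes $P=v^2$. This does not decrease the number of components.

The constraints on configurations (discs, balls, intervals, windows, $0<t<t_*$, $F(z)\in U^1$, separation) are given by polynomials in $x$ and in the values of $\bF$. Let $\beta$ be the product of their squares. It does not vanish on configurations. By Lemma \ref{box}(1), it tends to $0$ along any sequence of configurations which has bounded free variables and leaves every compact set. Add a free variable $v_0$ and the equation $v_0\beta=1$.

Let $P$ be the sum of the squares of all the equations, and let $v$ now denote the vector of all free variables. For $\delta>0$ and $c_1<1$, the function $P_\delta=P+\delta|v|^2$ has a compact sublevel set $\{P_\delta\le c_1\}$.

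Take $B$ solutions in distinct components, all with $|v|\le c_0$. They lie in the compact sets $\{P_\delta\le\delta c_0^2\}$, which decrease to a subset of $\{P=0\}$ as $\delta\to0$. So for $\delta$ small, and then for $c_1$ slightly larger than $\delta c_0^2$, they lie in distinct components of $\{P_\delta<c_1\}$. By Sard's theorem, for almost every small linear form $l$ the function $P_\delta-l$ has a non-degenerate minimum in each of these components. The equations $dP_\delta=l$, multiplied by the non-vanishing denominators $P_j$ of the chain, form the required square system.

\smallskip
\noindent{\sc Second part.} Replace $\phi_l(s_l)$ by a new free variable $v$ in the equations $\mathcal E=0$ and in $Q_l$. Keep $s_l$ in its interval by two inequalities. Set
\[
\Theta=\det\bigl(d\mathcal E,\ P_l\,dv-Q_l\,ds_l\bigr).
\]
After clearing denominators, $\{\mathcal E=0,\ \Theta^2>0\}$ is a system with a chain of length $l-1$. Its solution set is a curve, oriented by $d\mathcal E$. The non-degenerate solutions of the original system are the zeroes of $v-\phi_l(s_l)$ on this curve. At such a zero, the derivative of $v-\phi_l(s_l)$ along the curve has the sign of $\Theta P_l$, which is constant on each component. Hence each component carries at most one zero.\qed

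\begin{thebibliography}{99}

\bibitem{AL} Ancona M., Letendre T., {\it Multijet bundles and application to the finiteness of moments for zeros of Gaussian fields}, arXiv:2307.10659.

\bibitem{Be} Belyakov L.A., {\it Bifurcation set in a system with homoclinic saddle curve}, Math. Notes 28 (1980), 910--916.

\bibitem{Bo} Bonckaert P., {\it Conjugacy of vector fields respecting additional properties}, J. Dynam. Control Systems 3 (1997), 419--432.

\bibitem{BK} Bronstein I.U., Kopanskii A.Ya., {\it Smooth Invariant Manifolds and Normal Forms}, World Scientific, 1994.

\bibitem{Gr} Grigoriev A., {\it On o-minimality of extensions of $\R$ by restricted generic smooth functions}, arXiv:math/0506109.

\bibitem{GY} Grigoriev A., Yakovenko S., {\it Topology of generic multijet preimages and blow-up via Newton interpolation}, J. Differential Equations 150 (1998), 349--362.

\bibitem{GR} Guimond L.-S., Rousseau C., {\it Finite cyclicity of finite codimension nondegenerate homoclinic loops with real eigenvalues in $\R^3$}, Qual. Theory Dyn. Syst. 2 (2001), 151--204.

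\bibitem{HA} {\it The Hilbert--Arnold problem: uniform finiteness of limit cycles in generic families of smooth vector fields on the sphere}, preprint (2026), arXiv:2612.11525.

\bibitem{HSY} Hunt B., Sauer T., Yorke J., {\it Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992), 217--238.

\bibitem{IY1} Ilyashenko Yu., Yakovenko S., {\it Finitely-smooth normal forms of local families of diffeomorphisms and vector fields}, Russian Math. Surveys 46:1 (1991), 1--43.

\bibitem{IY2} Ilyashenko Yu., Yakovenko S., {\it Finite cyclicity of elementary polycycles in generic families}, in: Concerning the Hilbert 16th Problem, Amer. Math. Soc. Transl. (2) 165 (1995), 21--95.

\bibitem{Ka1} Kaloshin V., {\it The Hilbert--Arnold problem and an estimate of the cyclicity of polycycles on the plane and in space}, Funct. Anal. Appl. 35 (2001), 146--147.

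\bibitem{Ka2} Kaloshin V., {\it Around Hilbert--Arnold problem}, lecture notes, arXiv:math/0111053.

\bibitem{Ka3} Kaloshin V., {\it The existential Hilbert 16-th problem and an estimate for cyclicity of elementary polycycles}, Invent. Math. 151 (2003), 451--512.

\bibitem{KH} Kaloshin V., Hunt B., {\it Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007), 89--170.

\bibitem{Ke} Kergin P., {\it A natural interpolation of $C^K$ functions}, J. Approx. Theory 29 (1980), 278--293.

\bibitem{Kh} Khovanskii A.G., {\it Fewnomials}, Transl. Math. Monographs 88, Amer. Math. Soc., 1991.

\bibitem{MM} Micchelli C.A., Milman P., {\it A formula for Kergin interpolation in $\R^k$}, J. Approx. Theory 29 (1980), 294--296.

\bibitem{Sh} Shilnikov L.P., {\it A contribution to the problem of the structure of an extended neighborhood of a rough equilibrium state of saddle-focus type}, Math. USSR Sbornik 10 (1970), 91--102.

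\bibitem{Ta} Takens F., {\it Partially hyperbolic fixed points}, Topology 10 (1971), 133--147.

\bibitem{Wo} Wongkew R., {\it Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. 159 (1993), 177--184.

\bibitem{Yo} Yomdin Y., {\it The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983), 495--515.

\end{thebibliography}
\end{document}
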